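\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title{\Large\textbf{Christoffel functions on general domains: exact growth rates\\ and a characterization of regular measures}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When polynomials of degree $\ell$ are fitted by least-squares to points drawn from a probability measure $\mu$, the sampling budget is governed by the maximum $K_\ell$ of the inverse Christoffel function on the support $D$ of $\mu$. The growth of $K_\ell$ is known for domains that can be compared with parallelepipeds, ellipsoids or model cusps. For general measures, the available criteria for subexponential growth are only sufficient. In this paper we give criteria that are also necessary.

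For the uniform measure on an arbitrary bounded set of $\R^d$ with positive volume, and more generally for densities in $L^q$ with $q>1$, we show that $K_\ell$ is determined, up to a factor $\ln K_\ell$ in the degree, by one potential-theoretic function that does not depend on $\ell$. This gives the exact growth exponent, characterizes the domains with polynomial growth, and proves the conjecture of Erd\H{o}s that his capacity condition is necessary for the regularity of a bounded weight.

For an arbitrary measure with compact non-pluripolar support in $\C^d$, we prove that regularity in the sense of Stahl and Totik is equivalent to a mass-density condition. In the plane, $\mu$ is regular if and only if the capacity of $\{z:\mu(B(z,t))\geq t^3\}$ tends to the capacity of $D$ as $t\to0$.

\medskip\noindent
\emph{MSC 2020:} 42C05, 41A17, 32U35, 31A15, 41A65
\end{abstract}

\section{Introduction}

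\subsection{Sampling budgets and Christoffel functions}

Let $\mu$ be a probability measure with compact support $D$ in $\R^d$ or $\C^d$. We write $\|\cdot\|$ for the norm of $L^2(\mu)$ and $\|\cdot\|_E$ for the uniform norm on a set $E$. Let $\P_\ell$ be the space of complex polynomials of total degree at most $\ell\geq1$, of dimension $n=\binom{\ell+d}{d}$. We always assume that $D$ is not pluripolar. This holds if $D$ has positive volume in $\R^d$, and for $d=1$ it means that $D$ has positive logarithmic capacity. The \emph{inverse Christoffel function} and its maximum are
\be
k_\ell(z):=\max_{p\in\P_\ell\setminus\{0\}}\frac{|p(z)|^2}{\|p\|^2}
\quad\text{and}\quad
K_\ell:=\max_{x\in D}k_\ell(x).
\ee
Since $\int k_\ell\,d\mu=n$, one has $K_\ell\geq n\geq\ell+1$.

The quantity $K_\ell$ enters approximation from point values in two ways.
\begin{enumerate}
\item[(i)] Standard least-squares, based on $M$ independent points drawn from $\mu$, is stable when $M$ is of order $K_\ell\ln n$, see \cite{CDL}.
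\item[(ii)] Sampling from $n^{-1}k_\ell\,d\mu$ lowers the number of evaluations to the order $n\ln n$, see \cite{CM}. On a general domain $k_\ell$ must first be estimated, and the offline procedure of \cite{Mig,DC} does so with a number of auxiliary points that is again of order $K_\ell\ln n$.
\end{enumerate}
This led Dolbeault and Cohen \cite{DC} to ask how fast $K_\ell$ grows when $\mu$ is the uniform measure on a general domain. Building on \cite{DP}, they obtained bounds $\mathcal O(n^r)$ with $r=2$ for Lipschitz domains, $r=\frac{d+1}d$ for smooth domains, and sharp rates for model cusps. Their method compares $D$ with reference domains. It leaves open which domains have polynomial growth, and what determines the exponent when no reference domain is available.

\subsection{Known criteria}

The weaker property $K_\ell^{1/\ell}\to1$ is called the \emph{Bernstein--Markov property}, and has a long history. For a compact set $E\subset\C^d$, the Siciak extremal function is
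\be
g_E(z):=\sup\Big\{\frac1m\ln|q(z)|\;:\;m\geq1,\ q\in\P_m,\ \|q\|_E\leq1\Big\}.
\ee
We denote by $g_E^*$ its upper semicontinuous regularization and set $g:=g_D^*$. The measure $\mu$ is called \emph{regular} if
\be
\limsup_{\ell\to\infty}\frac1{2\ell}\ln k_\ell(z)\leq g(z),\quad z\in\C^d.
\label{reg}
\ee
For $d=1$, this is the class $\mathbf{Reg}$ of Stahl and Totik, usually defined by $\gamma_\ell^{1/\ell}\to1/\capa(D)$, where $\gamma_\ell$ is the leading coefficient of the orthonormal polynomial of degree $\ell$. Indeed, membership in $\mathbf{Reg}$ implies \eqref{reg} by \cite[Theorem 3.2.1]{ST}. Conversely, if $D\subset\{|z|\leq a\}$, the zeros lie in this disc, so $\gamma_\ell(|z|-a)^\ell\leq k_\ell(z)^{1/2}$ for $|z|>a$, and one lets $z\to\infty$ in \eqref{reg}. When $g_D$ is continuous, regularity is the same as the Bernstein--Markov property. These properties are the standard hypotheses for root asymptotics of orthogonal polynomials \cite{ST} and for the convergence of $n^{-1}k_\ell\,d\mu$ to the equilibrium measure \cite{BBW}.

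Three successive sufficient conditions are relevant here.
\begin{enumerate}
\item[(i)] A weight $w$ on $[-1,1]$ is regular if $w>0$ almost everywhere \cite{ET}.
\item[(ii)] More generally, it is regular if the set $\{w>0\}$ keeps a capacity close to $\frac12$ after the removal of any set of small measure \cite{EF,Ul}. Erd\H{o}s conjectured that this condition is also necessary for bounded weights, see \cite{EF} and the discussions in \cite[Chapter 4]{ST} and \cite{BLPW}.
\item[(iii)] If $g_D$ is continuous, $\mu$ is regular as soon as the points $z$ with $\mu(B(z,t))\geq t^\kappa$ have asymptotically full capacity as $t\to0$, for some $\kappa>0$. This \emph{mass-density condition} is due to Stahl and Totik \cite[\S4.2]{ST} for $d=1$, and to Bloom and Levenberg \cite{BL} in several variables.
\end{enumerate}
To our knowledge, no necessary and sufficient condition of this kind was known, even on an interval. We refer to the survey \cite{BLPW} for this problem.

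\subsection{Results and layout}

The obstacle to proving necessity is that $g_E$ involves polynomials of all degrees, while $K_\ell$ only constrains those of degree $\ell$. In \S2 we show how to replace a polynomial of any degree by one of prescribed degree $\ell$, at the price of averaging at a scale $\delta$ and of a factor $\delta^{-d}$. This is the argument by which Demailly \cite{De} approximates plurisubharmonic functions. We use it with $\ln(1/\delta)$ comparable to $\ln K_\ell$, or to a small multiple of $\ell$. The closest earlier result in spirit is the recent theorem of Bia\l as-Cie\.z and Pierzcha\l a \cite{BP}, which deduces H\"older continuity of $g_D$ from Markov's inequality. It concerns uniform norms only, and we do not use it.

In \S3 we consider measures on $\R^d$ with a density in $L^q$, $q>1$. With no assumption on the geometry of $D$, we compare $K_\ell$ from both sides with the function
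\be
R(s):=\sup\{g_E(x)\;:\;x\in D,\ E\subset D\text{ compact},\ \mu(E)\geq1-s\},\quad 0<s<1.
\label{defR}
\ee
It follows that the growth exponent of $K_\ell$ with respect to $n$ is exactly $1/(d\alpha)$, where $\alpha$ is the H\"older exponent of $R$ at $0$. We also characterize polynomial growth in terms of $g_D$ and of the mass of balls, and prove the conjecture of Erd\H{o}s.

In \S4 we turn to arbitrary measures on $\C^d$. Theorem \ref{theoreg} shows that the mass-density condition, for balls with arbitrary centers, is necessary and sufficient for regularity. No continuity of $g_D$ is needed in either direction. We end with a characterization of the Bernstein--Markov property on any non-pluripolar support.

\section{Extremal functions and reduction of the degree}

\subsection{Background}

Balls $B(z,t)$ are closed balls of $\C^d$, and psh stands for plurisubharmonic. The definition of $g_E$ shows that $g_E\geq0$, that $g_E=0$ on $E$, and that for $p\in\P_\ell$ and $T>0$,
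\be
\|p\|_E\leq T\implies|p(z)|\leq Te^{\ell g_E(z)},\quad z\in\C^d.
\label{BW}
\ee
We use the following classical facts.
\begin{enumerate}
\item[(F1)] If the compact set $E$ is not pluripolar, then $g_E^*$ is psh and locally bounded, and the set $\{g_E^*>g_E\}$ is pluripolar. If $E$ is pluripolar, then $g_E$ is unbounded on every ball. See \cite[Chapters 4 and 5]{Kl}.
\item[(F2)] Let $(u_j)$ be psh on $\C^d$ and locally uniformly bounded from above. Unless $u_j\to-\infty$ locally uniformly, a subsequence converges in $L^1_{\rm loc}$ and almost everywhere to a psh function $u\not\equiv-\infty$. Whenever $u_j\to u$ in $L^1_{\rm loc}$, Hartogs' lemma gives $\limsup_j\max_Fu_j\leq\max_Fu$ for every compact set $F$. An inequality between two psh functions that holds almost everywhere holds everywhere. See \cite[\S3.2]{Ho}.
\item[(F3)] There is a constant $c_d$ such that, for every psh function $\varphi$ on $\C^d$ and every $z_0$ with $\varphi(z_0)>-\infty$, there exists an entire function $f$ with
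\be
f(z_0)=e^{\varphi(z_0)/2}\quad\text{and}\quad
\int_{\C^d}\frac{|f(z)|^2e^{-\varphi(z)}}{(1+|z-z_0|^2)^{d+1}}\,dz\leq c_d.
\ee
This is the Ohsawa--Takegoshi theorem \cite{OT} for extension from a point, in the form given in \cite{Oh}.
\end{enumerate}

In dimension one, convergence of extremal functions can be read on the capacities.

\begin{lemma}
\label{lemcap}
Let $d=1$ and let $E_j$ be compact sets with $\max_{E_j}\dist(\cdot,D)\to0$. If $\capa(E_j)\to\capa(D)$, then $\limsup_jg_{E_j}(z_j)\leq g(z)$ whenever $z_j\to z$. Conversely, if $\limsup_jg_{E_j}(z)\leq g(z)$ for all $z$, then $\capa(E_j)\to\capa(D)$.
\end{lemma}

\begin{proof}
If $\capa(E)>0$, the equilibrium measure $\nu_E$ is the unique probability measure on $E$ that maximizes $I(\nu)=\iint\ln|x-y|\,d\nu\,d\nu$. One has $I(\nu_E)=\ln\capa(E)$ and $g_E^*(z)=\int\ln|z-y|\,d\nu_E(y)-\ln\capa(E)$, see \cite{Ra}. Weak limits of the $\nu_{E_j}$ are carried by $D$ and $I$ is upper semicontinuous. Hence $\limsup\capa(E_j)\leq\capa(D)$, and $\nu_{E_j}\to\nu_D$ if the capacities converge to $\capa(D)$. The first claim follows from the upper semicontinuity of $\ln|z-y|$.

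For the converse, let all the sets lie in $\{|z|\leq a\}$. For $|z|>a$, the Fekete polynomials of $E_j$ give $g_{E_j}(z)\geq\ln(|z|-a)-\ln\capa(E_j)$, while $g(z)\leq\ln(|z|+a)-\ln\capa(D)$. Letting $j\to\infty$ and then $z\to\infty$ yields $\liminf\capa(E_j)\geq\capa(D)$.
\end{proof}

\subsection{Reducing the degree}

Given a function $u$, we denote by $u_\delta(z)$ its mean value over $B(z,\delta)$. In the next lemma, the constant depends neither on $m$ nor on $\ell$.

\begin{lemma}
\label{lemred}
Let $B_0\subset\C^d$ be a ball. There is a constant $C_0\geq1$, depending only on $d$ and on the radius of $B_0$, with the following property. Let $q\in\P_m$ and $u:=\frac1m\ln|q|$, and let $z_0\in B_0$ be such that $q(z_0)\neq0$. Then, for every $\ell\geq1$, there exists $p\in\P_\ell$ such that
\be
|p(z_0)|=e^{\ell u(z_0)}\quad\text{and}\quad
|p(z)|\leq C_0\,\delta^{-d}e^{\ell u_\delta(z)},\quad z\in B_0,\ 0<\delta\leq1.
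\ee
\end{lemma}

\begin{proof}
Let $p$ be the entire function given by (F3) for $\varphi=2\ell u$. Since $e^{2\ell u(z)}$ is bounded by a multiple of $(1+|z-z_0|^2)^\ell$, we have
\[
\int_{\C^d}|p(z)|^2(1+|z-z_0|^2)^{-\ell-d-1}\,dz<\infty.
\]
The homogeneous components of $p$ in the variable $z-z_0$ are orthogonal on spheres centered at $z_0$. A nonzero component of degree $j$ therefore forces $\int_1^\infty t^{2j-2\ell-3}\,dt<\infty$, that is, $j\leq\ell$. Thus $p\in\P_\ell$.

Write $B=B(z,\delta)$. The sub-mean inequality for $\ln|p|$ and Jensen's inequality give
\[
\ln|p(z)|^2\leq2\ell u_\delta(z)+\frac1{|B|}\int_B\ln\big(|p|^2e^{-2\ell u}\big)
\leq2\ell u_\delta(z)+\ln\Big(\frac1{|B|}\int_B|p|^2e^{-2\ell u}\Big).
\]
By (F3), the last integral is at most $c_d\big(1+(1+\operatorname{diam}B_0)^2\big)^{d+1}$. We conclude since $|B|=\pi^d\delta^{2d}/d!$.
\end{proof}

\subsection{Small translations}

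On the real cube $Q:=[-1,1]^d$, the averaging in Lemma \ref{lemred} has little effect outside of a small set, again uniformly in the degree.

\begin{lemma}
\label{lemtrans}
Let $q\in\P_m\setminus\{0\}$, $u:=\frac1m\ln|q|$ and $c:=d\,2^{d+1}$. For all $w\in\C^d$ and $\delta>0$,
\be
\int_Q\big(u(x+w)-u(x)\big)_+\,dx\leq c\,|w|^{1/2}
\quad\text{and}\quad
\int_Q(u_\delta-u)_+\,dx\leq c\,\delta^{1/2}.
\ee
\end{lemma}

\begin{proof}
Let $w^j:=(w_1,\dots,w_j,0,\dots,0)$. We write $u(x+w)-u(x)$ as the sum over $j=1,\dots,d$ of the differences $u(x+w^j)-u(x+w^{j-1})$, which are finite almost everywhere on $Q$. For almost every value of the other coordinates, $x_j\mapsto q(x+w^{j-1})$ is a nonzero polynomial with at most $m$ roots $a_i$. The $j$-th difference is then
\[
\frac1m\sum_i\ln\Big|1+\frac{w_j}{x_j-a_i}\Big|\leq\frac1m\sum_i\frac{|w_j|^{1/2}}{|x_j-a_i|^{1/2}},
\]
because $\ln(1+y)\leq\sqrt y$. As $\int_{-1}^1|t-a|^{-1/2}dt\leq4$ for every $a\in\C$, the first bound follows. The second one is obtained by averaging over $w\in B(0,\delta)$.
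\end{proof}

\section{Growth rates on general domains}

Throughout this section, $D\subset\R^d$. After an affine change of variables we may take $D\subset Q$. We assume that for some $A\geq1$ and $\theta\in\,]0,1]$,
\be
\mu(F)\leq A\,|F|^\theta\quad\text{for all Borel sets }F\subset\R^d.
\label{dens}
\ee
By H\"older's inequality this covers all densities in $L^q$ with $q>1$. In particular it covers the uniform measure on any bounded set of positive volume.

\subsection{A two-sided estimate}

The function $R$ in \eqref{defR} is non-decreasing. The number $R(s)$ is the best constant for which the Remez inequality $\|q\|_D\leq e^{mR(s)}\|q\|_E$ holds in all degrees $m$, for all compact sets $E\subset D$ with $\mu(E)\geq1-s$. The first bound below is the usual way of deducing a Nikolskii inequality from a Remez inequality, see \cite{TT} for such relations in a fixed space. The new point is the second bound, in which a single degree controls all the others.

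\begin{theorem}
\label{theomain}
Assume \eqref{dens}. There is a constant $C_1=C_1(d,A,\theta)$ such that, for all $\ell\geq1$,
\be
K_\ell\leq\overline K_\ell:=\inf_{0<s<1}\frac{e^{2\ell R(s)}}s
\label{upper}
\ee
and
\be
R\Big(\frac1{4K_\ell}\Big)\leq C_1\frac{\ln K_\ell}\ell.
\label{lower}
\ee
Consequently,
\be
\ln K_\ell\leq\ln\overline K_\ell\leq(2C_1+3)\ln K_\ell,
\qquad\text{and}\qquad
\overline K_m\leq4e^{2C_1}K_\ell\quad\text{for }m\leq\frac\ell{\ln K_\ell}.
\label{framing}
\ee
\end{theorem}

\begin{proof}
Let $p\in\P_\ell$ with $\|p\|=1$. The compact set $E=\{x\in D:|p(x)|^2\leq1/s\}$ has measure at least $1-s$. By \eqref{BW}, $\|p\|_D^2\leq e^{2\ell R(s)}/s$, which proves \eqref{upper}.

For \eqref{lower}, set $s:=1/(4K_\ell)$. Let $E\subset D$ be compact with $\mu(E)\geq1-s$, let $q\in\P_m$ with $\|q\|_E\leq1$, and let $x_0\in D$ with $q(x_0)\neq0$. We have to bound $u(x_0)$, where $u=\frac1m\ln|q|$. Define $\delta\in\,]0,1]$ by
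\be
A\,(c\,\ell\,\delta^{1/2})^\theta=s.
\ee
Since $K_\ell\geq\ell+1\geq2$, we have $\ln(1/\delta)\leq C\ln K_\ell$ with $C=C(d,A,\theta)$. By Lemma \ref{lemtrans}, the set
\[
F:=\{x\in Q:u_\delta(x)>u(x)+1/\ell\}
\]
has volume at most $c\,\ell\,\delta^{1/2}$, so that $\mu(F)\leq s$.

Let $p\in\P_\ell$ be given by Lemma \ref{lemred}, with $z_0=x_0$ and a fixed ball $B_0\supset Q$. On $E\setminus F$ one has $u_\delta\leq1/\ell$, and therefore $|p|\leq T:=e\,C_0\,\delta^{-d}$. The rest of $D$ has measure at most $2s$, and there $|p|^2\leq K_\ell\|p\|^2$. Hence
\[
\|p\|^2\leq T^2+2sK_\ell\|p\|^2=T^2+\tfrac12\|p\|^2.
\]
It follows that
\[
e^{2\ell u(x_0)}=|p(x_0)|^2\leq K_\ell\|p\|^2\leq2K_\ell T^2.
\]
Taking logarithms gives $u(x_0)\leq C_1\ell^{-1}\ln K_\ell$, and \eqref{lower} follows by taking the supremum over $q$, $x_0$ and $E$.

Finally, the choice $s=1/(4K_\ell)$ in the definition of $\overline K_m$ gives
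\be
K_m\leq\overline K_m\leq4K_\ell^{1+2C_1m/\ell},\quad m,\ell\geq1,
\label{onedegree}
\ee
which contains \eqref{framing}.
\end{proof}

\begin{remark}
The logarithm in \eqref{lower} cannot be removed. Take the uniform measure on $D=[-1,0]\cup[h,h+h^3]$ with $h$ small, for which $A=\theta=1$, and let $\ell=\lfloor\ln(1/h)/(6\sqrt h)\rfloor$. One has $\sqrt x\leq g_{[-1,0]}(x)\leq2\sqrt x$ for $0\leq x\leq1$. By \eqref{BW} and the Nikolskii inequality on $[-1,0]$, we get $K_\ell\leq2(\ell+1)^2e^{6\ell\sqrt h}\leq h^{-3}/4$. Thus $E=[-1,0]$ is admissible for $s=1/(4K_\ell)$, and $R(s)\geq\sqrt h\geq\ln K_\ell/(21\ell)$.
\end{remark}

\subsection{Polynomial growth}

We can now identify the growth rate on any domain. Define
\be
r:=\limsup_{\ell\to\infty}\frac{\ln K_\ell}{\ln n}\in[1,\infty]
\quad\text{and}\quad
\alpha:=\liminf_{s\to0}\frac{\ln R(s)}{\ln s}.
\ee
By \eqref{lower}, $R$ is bounded near $0$, so that $\alpha\geq0$.

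\begin{theorem}
\label{theopoly}
Assume \eqref{dens}. For every $\rho>0$,
\be
R(s)=\mathcal O(s^{1/\rho})\implies K_\ell=\mathcal O(\ell^\rho)\implies R(s)=\mathcal O\big(s^{1/\rho}\ln(1/s)\big).
\label{chain}
\ee
In particular,
\be
r=\frac1{d\alpha},
\ee
with $r=\infty$ when $\alpha=0$. Moreover, $r$ is finite if and only if there exist $\beta,\kappa>0$ such that, for all sufficiently small $t>0$ and all $x\in D$,
\be
g_D\leq t^\beta\ \text{ on }B(x,t)\quad\text{and}\quad\mu(B(x,t))\geq t^\kappa.
\label{geom}
\ee
\end{theorem}

\begin{proof}
The first implication follows from \eqref{upper} with $s=\ell^{-\rho}$. For the second one, suppose that $K_\ell\leq C\ell^\rho$ for all $\ell$. Given a small $s$, take $\ell=\lfloor(4Cs)^{-1/\rho}\rfloor$. Then $s\leq1/(4K_\ell)$, and \eqref{lower} gives $R(s)\leq C_1\ln(1/s)/\ell$. This proves \eqref{chain}, and the formula for $r$ follows since $\ln n/\ln\ell\to d$.

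Assume now that $r<\infty$, so that $R(s)\leq s^a$ for some $a>0$ and all small $s$. Let $x\in D$, $|w|\leq t$, and $q\in\P_m\setminus\{0\}$ with $\|q\|_D\leq1$. With $u=\frac1m\ln|q|$, consider the compact set
\[
E:=\{y\in D:u(y+w)\leq t^{1/4}\}.
\]
Since $u\leq0$ on $D$, Lemma \ref{lemtrans} gives $|D\setminus E|\leq c\,t^{1/4}$. Applying \eqref{BW} to $q(\cdot+w)$, we find
\[
u(x+w)\leq t^{1/4}+R\big(A\,c^\theta t^{\theta/4}\big).
\]
This yields the first half of \eqref{geom}.

For the second half, let $s=\mu(B(x,t))$, which we may assume to be small, and let $E=\{y\in D:|y-x|\geq t\}$. The quadratic polynomial $y\mapsto1-\frac1{4d}\sum_i(y_i-x_i)^2$ equals $1$ at $x$ and takes its values in $[0,1-\frac{t^2}{4d}]$ on $E$. Therefore $\frac{t^2}{8d}\leq g_E(x)\leq R(s)\leq s^a$, as required.

The converse is classical, and we recall the argument. Assume \eqref{geom}, let $\ell$ be large and $t=\ell^{-1/\beta}$. Take $p\in\P_\ell$ and $x\in D$ with $|p(x)|=\|p\|_D=1$. By \eqref{BW}, $|p|\leq e$ on $B(x,t)$. The Schwarz lemma then gives $|p|\geq\frac12$ on $B(x,t/8)$. Hence $K_\ell\leq4(8\ell^{1/\beta})^\kappa$.
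\end{proof}

\begin{remark}
For the uniform measure on a convex body, the Remez inequality of Brudnyi and Ganzburg \cite{BG} gives $R(s)=\mathcal O(s^{1/(2d)})$, and \eqref{chain} returns the bound $K_\ell=\mathcal O(n^2)$. In the other direction, each rate obtained in \cite{DC} determines $\alpha$. For instance, $\alpha=\frac1{d+1}$ for $\mathcal C^2$ domains. On an irregular domain, evaluating $R$ remains a problem of potential theory, for which we do not claim an explicit geometric formula.
\end{remark}

The exponent $r$ also measures the true cost of the offline stage. Given independent points $z^1,\dots,z^M$ with law $\mu$, let $\widetilde k_\ell$ be the inverse Christoffel function of their empirical measure, with values in $[1,\infty]$.

\begin{cor}
Assume \eqref{dens} and $\alpha>0$, and let $\eps>0$. If $M=M(\ell)\geq n^{\frac1{d\alpha}+\eps}$, then $\frac23k_\ell\leq\widetilde k_\ell\leq2k_\ell$ on $D$ with probability tending to one. If $M(\ell)\leq n^{\frac1{d\alpha}-\eps}$, there is a sequence of degrees along which, with probability tending to one, $\sup_D\widetilde k_\ell/k_\ell$ grows faster than any power of $\ell$.
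\end{cor}

\begin{proof}
By \cite[\S3.2]{DC}, the framing holds with probability at least $1-\eta$ as soon as $M\geq10K_\ell\ln(2n/\eta)$. Together with Theorem \ref{theopoly}, this gives the first claim.

For the second claim, consider the infinitely many $\ell$ such that $K_\ell\geq n^{r-\eps/2}$. Take $p\in\P_\ell$ and $x\in D$ with $|p(x)|=1$ and $\|p\|^2=1/K_\ell$, and put $j=\lceil\ln^2\ell\rceil$. Since $\mu(\{|p|>\frac12\})\leq4/K_\ell$ and $M(j\ell)=o(K_\ell)$, with probability tending to one all $M(j\ell)$ points satisfy $|p(z^i)|\leq\frac12$. Testing with $p^j$ then gives $\widetilde k_{j\ell}(x)\geq4^j$, while $k_{j\ell}(x)$ is bounded by a power of $\ell$.
\end{proof}

\subsection{Subexponential growth and the conjecture of Erd\H{o}s}

The condition $R(s)\to0$ is a uniform version of the notion of determining measure, and its sufficiency for the Bernstein--Markov property is known \cite{Ul,BBW}. Under \eqref{dens}, it is also necessary.

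\begin{theorem}
\label{theosub}
Assume \eqref{dens}. Then
\be
\lim_{\ell\to\infty}K_\ell^{1/\ell}=1\iff\liminf_{\ell\to\infty}K_\ell^{1/\ell}=1\iff\lim_{s\to0}R(s)=0.
\ee
\end{theorem}

\begin{proof}
By \eqref{lower} and monotonicity, $\lim_{s\to0}R(s)\leq C_1\ell^{-1}\ln K_\ell$ for every $\ell$. By \eqref{upper}, $\limsup_\ell K_\ell^{1/\ell}\leq e^{2R(s)}$ for every $s$.
\end{proof}

\begin{cor}
\label{corerdos}
Let $d\mu=w\,dx$ be a probability measure with support $[-1,1]$, where $w\in L^q$ for some $q>1$. Then $\mu$ is regular if and only if
\be
\lim_{s\to0}\ \inf\{\capa(E)\;:\;E\subset[-1,1]\text{ compact},\ \mu(E)\geq1-s\}=\frac12.
\label{erdos}
\ee
\end{cor}

\begin{proof}
On $D=[-1,1]$, regularity is equivalent to $K_\ell^{1/\ell}\to1$, by \cite[Theorem 3.2.3]{ST} or by Theorem \ref{theoreg} below. In view of Theorem \ref{theosub}, it suffices to check that, for compact sets $E_j\subset D$, one has $\sup_Dg_{E_j}\to0$ if and only if $\capa(E_j)\to\frac12$. The direct implication follows from Lemma \ref{lemcap}, since $g_{E_j}\leq g_D+\sup_Dg_{E_j}$ on $\C$. The reverse one follows from the first part of that lemma and the compactness of $D$, since $g=0$ on $D$.
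\end{proof}

On the set $\{w>0\}$, the measure $\mu$ and the Lebesgue measure are finite and mutually absolutely continuous. Therefore \eqref{erdos} is the condition of Erd\H{o}s recalled in \S1.2, and the case of bounded $w$ is his conjecture.

\section{General measures}

We now drop \eqref{dens} and let $\mu$ be any probability measure with compact non-pluripolar support $D\subset\C^d$. Lemma \ref{lemtrans} is no longer of use, and atomic measures show that $R$ is no longer the right quantity: it is infinite for such measures, although they can be regular. We work instead with the compact sets
\be
G_t^\kappa:=\{z\in\C^d:\mu(B(z,t))\geq t^\kappa\},\quad t,\kappa>0,
\ee
with the convention $g_\emptyset=\infty$. The mass-density condition with exponent $\kappa$ reads
\be
\limsup_{t\to0}g_{G_t^\kappa}(z)\leq g(z),\quad z\in\C^d.
\label{MD}
\ee

\subsection{Discarding the irregular points}

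A polynomial may be much larger near the points of $D$ where $g>0$ than on the rest of $D$. The next lemma removes this effect. It is used in both directions of the main theorem, and it matters there that the gain $\eta/2$ in \eqref{q1} does not depend on $\tau$.

\begin{lemma}
\label{lemirr}
Let $\eta>0$, $z_0\in\C^d$, $\ell_j\to\infty$, and let $p_j\in\P_{\ell_j}$ satisfy
\be
|p_j(z_0)|\geq e^{\ell_j(g(z_0)+\eta)}.
\label{excess}
\ee
For every $\tau>0$, there exist a point $z_1\in\C^d$, a neighborhood $U$ of $D$ and, for infinitely many $j$, polynomials $q_j\in\P_{m_j}$ with $\ell_j\leq m_j\leq2\ell_j$, such that
\begin{align}
|q_j|&\leq e^{-\eta\ell_j/2}\,|p_j|\quad\text{on }D,\label{q1}\\
|q_j|&\leq e^{\tau\ell_j}\quad\text{on }U,\label{q2}\\
|q_j(z_1)|&\geq e^{m_jg(z_1)-\tau\ell_j}.\label{q3}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: normalization.} Let $a_j:=\ell_j^{-1}\ln\|p_j\|_D$ and $u_j:=\ell_j^{-1}\ln|p_j|-a_j$. Then $u_j\leq g$ and $\max_Du_j=0$. By (F2), we may pass to a subsequence that converges in $L^1_{\rm loc}$ and almost everywhere to a psh function $u\leq g$. The number $b:=\sup_{\C^d}(u-g)$ is finite. By \eqref{excess} and Hartogs' lemma,
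\[
\limsup_j\,(\eta-a_j)\leq u(z_0)-g(z_0)\leq b.
\]
Thus $a_j+b\geq\eta/2$ for large $j$. We set $v_j:=u_j-b$ and $v:=u-b$, so that $\sup(v-g)=0$.

\emph{Step 2: an auxiliary polynomial.} The set $S:=\{v>g-\tau/4\}$ has positive volume in $\C^d$, since otherwise $v\leq g-\tau/4$ would hold everywhere. Fix a ball $B\supset D$ with $|S\cap B|>0$. Consider the functions
\[
w=\frac1k\ln|h|,\qquad k\geq1,\quad h\in\P_k,\quad\|h\|_B=1.
\]
They satisfy $w\leq g_B$ and $\max_Bw=0$, so they form a bounded subset of $L^1(B)$ by (F2). Hence there is a constant $C'$ such that each of them is at least $-C'$ on a subset of $S\cap B$ of positive volume. Fix $\lambda\in\,]0,1]$ such that
\be
\lambda\Big(C'+\sup_Bg\Big)\leq\frac\tau4.
\label{lambda}
\ee

The set $Z:=\{x\in D:v(x)\geq\tau/2\}$ is compact. It is contained in $\{x\in D:g(x)>0\}$, so it is pluripolar by (F1). If $Z$ is not empty, $g_Z$ is unbounded on $B$, which means that $h$ can be chosen with $\max_Zw$ as negative as we wish. We choose it so that $v+\lambda w<0$ on $Z$. If $Z$ is empty, we take $h=1$. In both cases, since $w\leq0$ on $D$,
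\be
v+\lambda w<\tau/2\quad\text{on }D.
\ee
By upper semicontinuity, this inequality persists on a compact neighborhood $U$ of $D$. We also pick $z_1\in S\cap B$ such that $w(z_1)\geq-C'$ and $v_j(z_1)\to v(z_1)$.

\emph{Step 3: conclusion.} Define
\[
q_j:=e^{-\ell_j(a_j+b)}\,p_j\,h^{\lfloor\lambda\ell_j/k\rfloor}
\quad\text{and}\quad
m_j:=\ell_j+k\lfloor\lambda\ell_j/k\rfloor.
\]
Then \eqref{q1} holds for large $j$, by Step 1 and because $|h|\leq1$ on $D$. The psh functions $\ell_j^{-1}\ln|q_j|$ converge to $v+\lambda w$ in $L^1_{\rm loc}$, so Hartogs' lemma gives \eqref{q2} for large $j$. Finally, by \eqref{lambda},
\[
\lim_j\frac{\ln|q_j(z_1)|}{\ell_j}=v(z_1)+\lambda w(z_1)\geq g(z_1)-\frac\tau4-\lambda C'\geq(1+\lambda)g(z_1)-\frac\tau2.
\]
Since $m_j/\ell_j\to1+\lambda$, this gives \eqref{q3} for large $j$.
\end{proof}

\subsection{The mass-density condition is necessary and sufficient}

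\begin{theorem}
\label{theoreg}
Let $\mu$ be a probability measure with compact non-pluripolar support $D\subset\C^d$. The following properties are equivalent:
\begin{enumerate}
\item[(i)] $\mu$ is regular;
\item[(ii)] condition \eqref{MD} holds for some $\kappa>0$;
\item[(iii)] condition \eqref{MD} holds for all $\kappa>2d$.
\end{enumerate}
If $g_D$ is continuous, they are also equivalent to $K_\ell^{1/\ell}\to1$.
\end{theorem}

\begin{proof}
It is clear that (iii) implies (ii).

\medskip\noindent
\emph{(i) implies (iii).} Suppose that \eqref{MD} fails for some $\kappa>2d$. Then there are $z_0$, $\eta>0$ and $t_j\to0$ such that the sets $G_j:=G^\kappa_{t_j}$ satisfy $g_{G_j}(z_0)>g(z_0)+2\eta$. For each $j$, there is therefore a function $u^j=\frac1m\ln|q|$, with $m$ and $q\in\P_m$ depending on $j$, such that
\[
u^j\leq0\ \text{ on }G_j\quad\text{and}\quad u^j(z_0)\geq g(z_0)+2\eta.
\]

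Consider the sets
\[
E_j:=\{x\in D:\mu(B(x,t_j/2))\geq t_j^\kappa\}.
\]
A maximal subset of $D\setminus E_j$ with mutual distances larger than $t_j/2$ has $\mathcal O(t_j^{-2d})$ points. The balls of radius $t_j/2$ centered at these points cover $D\setminus E_j$, and each has mass less than $t_j^\kappa$. Hence
\be
\mu(D\setminus E_j)=\mathcal O(t_j^{\kappa-2d}).
\label{bad}
\ee
On the other hand, $B(x,t_j/2)\subset G_j$ for all $x\in E_j$. With $\delta=t_j/2$, this shows that $u^j_\delta\leq0$ on $E_j$.

We apply Lemma \ref{lemred} to $u^j$, with a fixed ball $B_0\supset D\cup\{z_0\}$ and the degree
\be
\ell_j:=\Big\lceil\frac{d+1}\eta\ln\frac1{t_j}\Big\rceil.
\ee
For large $j$, we have $C_0\delta^{-d}\leq t_j^{-d-1}\leq e^{\eta\ell_j}$. After dividing by $e^{\eta\ell_j}$, we obtain polynomials $p_j\in\P_{\ell_j}$ that satisfy \eqref{excess} and $|p_j|\leq1$ on $E_j$. By \eqref{bad}, there is also $\eps\in\,]0,\eta/2]$, depending only on $\eta$, $\kappa$ and $d$, such that $\mu(D\setminus E_j)\leq e^{-2\eps\ell_j}$ for large $j$.

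Now use Lemma \ref{lemirr} with $\tau=\eps/4$. Applying \eqref{q1} on $E_j$ and \eqref{q2} on $D\setminus E_j$, we get
\[
\|q_j\|^2\leq e^{-\eta\ell_j}+e^{2(\tau-\eps)\ell_j}\leq2e^{2(\tau-\eps)\ell_j}.
\]
Combined with \eqref{q3}, this yields
\[
k_{m_j}(z_1)\geq\tfrac12\exp\big(2m_jg(z_1)+\eps\ell_j\big)
\]
for infinitely many $j$. Since $\ell_j\geq m_j/2$, the measure $\mu$ is not regular.

\medskip\noindent
\emph{(ii) implies (i).} Suppose that $\mu$ is not regular. Then there are $z_0$, $\eta>0$, $\ell_j\to\infty$ and $p_j\in\P_{\ell_j}$ with $\|p_j\|=1$ such that \eqref{excess} holds. Given any $\kappa>0$, we set
\[
\eps:=\frac\eta{\kappa+2},\qquad\tau:=\frac\eps4,\qquad t_j:=e^{-\eps\ell_j},
\]
and we apply Lemma \ref{lemirr}. By \eqref{q1}, $\|q_j\|\leq e^{-\eta\ell_j/2}$. If $z\in G_{t_j}^\kappa$, the ball $B(z,t_j)$ therefore contains a point $y\in D$ with
\[
|q_j(y)|\leq t_j^{-\kappa/2}\|q_j\|\leq e^{-\eps\ell_j}.
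\]
By \eqref{q2} and Cauchy's estimates, $|\nabla q_j|\leq Ce^{\tau\ell_j}$ on a fixed neighborhood of $D$, which contains $B(y,t_j)$ when $j$ is large. For such $j$,
\[
|q_j(z)|\leq e^{-\eps\ell_j}+Ce^{(\tau-\eps)\ell_j}\leq e^{(2\tau-\eps)\ell_j},\quad z\in G^\kappa_{t_j}.
\]
Comparing \eqref{BW} with \eqref{q3}, we obtain
\[
g_{G^\kappa_{t_j}}(z_1)\geq g(z_1)+(\eps-3\tau)\frac{\ell_j}{m_j}\geq g(z_1)+\frac\eps8
\]
for infinitely many $j$. Thus \eqref{MD} fails for every $\kappa>0$.

\medskip\noindent
\emph{The last statement.} By \eqref{BW}, $k_\ell\leq K_\ell e^{2\ell g}$, so $K_\ell^{1/\ell}\to1$ implies regularity. Conversely, let $\mu$ be regular and $g_D$ continuous, so that $g=0$ on $D$. Suppose that there are $\eta>0$, $\ell_j\to\infty$ and $p_j\in\P_{\ell_j}$ with $\|p_j\|=1$ and $\|p_j\|_D\geq e^{\eta\ell_j}$. By (F2), a subsequence of $u_j=\ell_j^{-1}\ln(|p_j|/\|p_j\|_D)$ converges to a psh function $u$. Regularity gives $u\leq g-\eta$ almost everywhere, hence everywhere. Then $\max_Du\leq-\eta$, which contradicts Hartogs' lemma because $\max_Du_j=0$.
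\end{proof}

The set $G_t^\kappa$ lies within distance $t$ of $D$. Lemma \ref{lemcap} thus turns Theorem \ref{theoreg} into the following description of the class $\mathbf{Reg}$.

\begin{cor}
Let $\mu$ be a probability measure on $\C$ whose support $D$ is compact and has positive capacity. Then $\mu\in\mathbf{Reg}$ if and only if
\be
\lim_{t\to0}\capa\big(\{z\in\C:\mu(B(z,t))\geq t^3\}\big)=\capa(D).
\ee
\end{cor}

\begin{remark}
In \cite{BL} the centers $z$ are restricted to $D$, which gives a condition that is a priori stronger than \eqref{MD}. It remains necessary when $D\subset\R^d$ is the closure of a domain with the inner cone condition, for example an interval or a Lipschitz domain. In that case, for $x\in D$, the set $D\cap B(x,t/2)$ contains a uniformly non-degenerate parallelepiped with vertex $x$ and size comparable to $t$. Since $g_{[0,1]}(\zeta)\leq2|\zeta|^{1/2}$, the extremal function of this parallelepiped is $\mathcal O(t^{1/2})$ on $B(x,t^2)$. If we only know that $u^j\leq0$ on $G_j\cap D$, we therefore still have $u^j_\delta\leq Ct_j^{1/2}$ on $E_j$, now with $\delta=t_j^2$. The proof that (i) implies (iii) goes through with $2d+1$ in place of $d+1$ in the definition of $\ell_j$, because $\ell_jt_j^{1/2}\to0$.
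\end{remark}

\subsection{Subexponential growth on arbitrary supports}

When $g_D$ is not continuous, the Bernstein--Markov property may be stronger than regularity. It is then characterized by a thickened version of \eqref{defR}. Let $E^\delta$ be the closed $\delta$-neighborhood of $E$ in $\C^d$, and define
\be
R(s,\delta):=\sup\{g_{E^\delta}(x)\;:\;x\in D,\ E\subset D\text{ compact},\ \mu(E)\geq1-s\}.
\ee

\begin{theorem}
Let $\mu$ be a probability measure with compact non-pluripolar support $D\subset\C^d$. Then $K_\ell^{1/\ell}\to1$ if and only if $\lim_{s\to0}R(s,s^a)=0$ for every $a>0$.
\end{theorem}

\begin{proof}
Assume that $K_\ell^{1/\ell}\to1$ and fix $a,b>0$. For small $s$, the degree $\ell=\lceil b\ln(1/s)\rceil$ satisfies $K_\ell\leq1/(2s)$. Let $\delta=s^a$, let $E\subset D$ be compact with $\mu(E)\geq1-s$, and let $u=\frac1m\ln|q|$ be nonpositive on $E^\delta$. For $x\in D$ with $q(x)\neq0$, Lemma \ref{lemred} provides $p\in\P_\ell$ with $|p(x)|=e^{\ell u(x)}$ and $|p|\leq T:=C_0s^{-ad}$ on $E$. Then $\|p\|^2\leq T^2+sK_\ell\|p\|^2$, so that
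\[
e^{2\ell u(x)}\leq2K_\ell T^2\leq C_0^2\,s^{-1-2ad}.
\]
Hence $\limsup_{s\to0}R(s,s^a)\leq(ad+\frac12)/b$, and $b$ is arbitrary.

For the converse, let $b$ be an upper bound for $g$ on the closed $2$-neighborhood of $D$. By \eqref{BW} and Cauchy's estimates, every $p\in\P_\ell$ satisfies $|\nabla p|\leq e^{b\ell}\|p\|_D$ within distance $1$ of $D$. Fix $\eps\in\,]0,\frac12[$, and set $s=e^{-2\eps\ell}$ and $a=\frac{b+1}{2\eps}$, so that $\delta:=s^a=e^{-(b+1)\ell}$. If $\|p\|=1$, the set $E=\{x\in D:|p(x)|\leq e^{\eps\ell}\}$ has measure at least $1-s$, and
\[
|p|\leq e^{\eps\ell}+e^{-\ell}\|p\|_D\quad\text{on }E^\delta.
\]
For large $\ell$ we have $R(s,\delta)\leq\eps$, and \eqref{BW} gives $\|p\|_D\leq e^{2\eps\ell}+e^{-\ell/2}\|p\|_D$. Therefore $\limsup K_\ell^{1/\ell}\leq e^{4\eps}$, and $\eps$ is arbitrary.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBW} R. Berman, S. Boucksom and D. Witt Nystr\"om, {\it Fekete points and convergence towards equilibrium measures on complex manifolds}, Acta Mathematica, 207 (2011), pp. 1--27.

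\bibitem{BP} L. Bia\l as-Cie\.z and R. Pierzcha\l a, {\it H\"older continuity of Green functions for Markov sets}, arXiv:2611.33131, 2026.

\bibitem{BL} T. Bloom and N. Levenberg, {\it Capacity convergence results and applications to a Bernstein--Markov inequality}, Transactions of the American Mathematical Society, 351 (1999), pp. 4753--4767.

\bibitem{BLPW} T. Bloom, N. Levenberg, F. Piazzon and F. Wielonsky, {\it Bernstein--Markov: a survey}, Dolomites Research Notes on Approximation, 8 (2015), pp. 75--91.

\bibitem{BG} Yu. Brudnyi and M. Ganzburg, {\it On an extremal problem for polynomials in $n$ variables}, Mathematics of the USSR-Izvestiya, 7 (1973), pp. 345--356.

\bibitem{CDL} A. Cohen, M. Davenport and D. Leviatan, {\it On the stability and accuracy of least squares approximations}, Foundations of Computational Mathematics, 13 (2013), pp. 819--834.

\bibitem{CM} A. Cohen and G. Migliorati, {\it Optimal weighted least-squares methods}, SMAI Journal of Computational Mathematics, 3 (2017), pp. 181--203.

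\bibitem{De} J.-P. Demailly, {\it Regularization of closed positive currents and intersection theory}, Journal of Algebraic Geometry, 1 (1992), pp. 361--409.

\bibitem{DP} Z. Ditzian and A. Prymak, {\it On Nikol'skii inequalities for domains in $\R^d$}, Constructive Approximation, 44 (2016), pp. 23--51.

\bibitem{DC} M. Dolbeault and A. Cohen, {\it Optimal sampling and Christoffel functions on general domains}, arXiv:2010.11040, 2020.

\bibitem{EF} P. Erd\H{o}s and G. Freud, {\it On orthogonal polynomials with regularly distributed zeros}, Proceedings of the London Mathematical Society, 29 (1974), pp. 521--537.

\bibitem{ET} P. Erd\H{o}s and P. Tur\'an, {\it On interpolation III}, Annals of Mathematics, 41 (1940), pp. 510--553.

\bibitem{Ho} L. H\"ormander, {\it Notions of convexity}, Birkh\"auser, 1994.

\bibitem{Kl} M. Klimek, {\it Pluripotential theory}, Oxford University Press, 1991.

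\bibitem{Mig} G. Migliorati, {\it Multivariate approximation of functions on irregular domains by weighted least-squares methods}, IMA Journal of Numerical Analysis, 41 (2021), pp. 1293--1317.

\bibitem{Oh} T. Ohsawa, {\it On the extension of $L^2$ holomorphic functions II}, Publications of the Research Institute for Mathematical Sciences, 24 (1988), pp. 265--275.

\bibitem{OT} T. Ohsawa and K. Takegoshi, {\it On the extension of $L^2$ holomorphic functions}, Mathematische Zeitschrift, 195 (1987), pp. 197--204.

\bibitem{Ra} T. Ransford, {\it Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem{ST} H. Stahl and V. Totik, {\it General orthogonal polynomials}, Cambridge University Press, 1992.

\bibitem{TT} V. Temlyakov and S. Tikhonov, {\it Remez-type and Nikol'skii-type inequalities: general relations and the hyperbolic cross polynomials}, Constructive Approximation, 46 (2017), pp. 593--615.

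\bibitem{Ul} J. L. Ullman, {\it On the regular behaviour of orthogonal polynomials}, Proceedings of the London Mathematical Society, 24 (1972), pp. 119--148.

\end{thebibliography}
\end{document}
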